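# Subquadratic approximate counting up to the uniqueness threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed maximum degree $\Delta$ and fugacity $\lambda<\lambda_c(\Delta)$, we approximate the hard-core partition function in time $O((n/\varepsilon)^{2-c})$, where $c=c(\Delta,\lambda)>0$. This answers a question of Chen, Chen, Liu and Zhang, whose algorithm requires $\lambda<1/(\Delta-1)$. The same holds for every permissive bounded-degree spin system with bounded total influence, including $q$-colourings with $q\ge 11\Delta/6$, where the previous bound was $q>65\Delta$. We also prove that bounded total influence is necessary and sufficient for perfect marginal sampling in constant expected time.

## 1. Introduction

### 1.1 Setting

Fix $q\ge2$, $\Delta\ge3$, a symmetric matrix $A\in\mathbb R_{\ge0}^{q\times q}$ and a vector $h\in\mathbb R_{>0}^q$. Let $G=(V,E)$ have $n$ vertices and maximum degree at most $\Delta$. For $\omega\in[q]^V$ put

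$$\mathrm{wt}(\omega)=\prod_{v}h(\omega_v)\prod_{uv\in E}A(\omega_u,\omega_v),\qquad Z=\sum_\omega \mathrm{wt}(\omega),\qquad \mu=\mathrm{wt}/Z.$$

To *approximate* $Z$ is to output a number in $(1\pm\varepsilon)Z$ with probability at least $3/4$, given $\varepsilon\in(0,1)$. The *hard-core model* gives each independent set $S$ weight $\lambda^{|S|}$. Its uniqueness threshold is $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$.

We assume the system is *permissive*: for any spins $e_1,\dots,e_\Delta$, some spin $e$ has $A(e,e_i)>0$ for all $i$. A *pinning* $\tau$ is a partial assignment with $A>0$ on every edge between assigned vertices. The unassigned vertices are *free*. A spin $e$ is *allowed* at a free vertex $v$ if the extension $\tau+(v,e)$ is a pinning. Every pinning extends greedily to all of $V$, so the conditional law $\mu^\tau$ and its marginals $\mu_v^\tau$ are defined.

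There is a constant $b>0$ such that $\mu_v^\tau(e)\ge b$ whenever $e$ is allowed. Indeed, condition further on all spins at distance at least 2 from $v$. The spin $e$ stays allowed, so its conditional probability is one of finitely many positive numbers. Now average.

For $X\sim\mu^\tau$ define the symmetric quantity

$$\Psi^\tau(v,u)=\sum_{e,f}\big|\mathrm{Cov}(\mathbf 1_{X_v=e},\mathbf 1_{X_u=f})\big|.$$

It vanishes if $v$ is pinned. If $v$ is free, then

$$\Psi^\tau(v,u)=2\sum_{e\text{ allowed}}\mu_v^\tau(e)\,d_{TV}\big(\mu_u^{\tau+(v,e)},\mu_u^\tau\big).\tag{1}$$

The system has *total influence at most $K$* on $G$ if $\sum_u\Psi^\tau(v,u)\le K$ for all $\tau$ and $v$. This is the $\ell_\infty$ form of spectral independence.

A system is *$C$-coupling independent* if any two laws $\mu^{\tau+(v,e)}$ and $\mu^{\tau+(v,e')}$ can be coupled with expected Hamming distance at most $C$. By (1), this implies total influence at most $2C+2$.

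A *perfect marginal sampler* takes $(\tau,v)$ and outputs a spin with law exactly $\mu_v^\tau$. Graphs are given as adjacency lists and pinnings as arrays. Reading one entry of the pinning is a *probe*. Arithmetic operations and biased coin flips have unit cost. Implicit constants depend only on the fixed parameters.

### 1.2 Previous results

For $\lambda<\lambda_c$, Weitz [We] gave a deterministic polynomial-time approximation scheme. Annealing [ŠVV] with optimal mixing [CLV21] takes time $\widetilde O(n^2/\varepsilon^2)$. For $\lambda>\lambda_c$ there is no polynomial-time scheme unless NP = RP [SS, GŠV].

Anand, Feng, Freifeld, Guo and Wang [AFFGW] obtained time $\widetilde O((n/\varepsilon)^{1+1/(2k)})$ for $\lambda<\Delta^{-k}/(\Delta-1)$. This is subquadratic when $k>1/2$.

Chen, Chen, Liu and Zhang [CCLZ] obtained subquadratic time for $\lambda<1/(\Delta-1)$, the widest range I know of on general bounded-degree graphs. They ask whether subquadratic counting is possible all the way up to the threshold. They show that a constant-time perfect marginal sampler would suffice. Such samplers were known for $\lambda<1/(\Delta-1)$, and under strong spatial mixing on graphs of subexponential growth [AJ].

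### 1.3 New results

Put $d=\Delta-1$ and let $p_*\in(0,1)$ solve $p_*=\lambda(1-p_*)^{d+1}$. Define

$$\alpha=dp_*,\qquad \theta_*=\frac{\ln d}{\ln (d/\alpha^2)}.$$

The function $p/(1-p)^{d+1}$ is increasing and equals $\lambda_c$ at $p=1/d$. So $\lambda<\lambda_c$ gives $\alpha<1$ and $\theta_*<1$.

**Theorem 1 (hard-core model).** Fix $0<\lambda<\lambda_c(\Delta)$ and $\theta\in(\theta_*,1)$. On all graphs of maximum degree at most $\Delta$:

- **(a)** $Z$ can be approximated in time $O(n\,(n/\varepsilon^2)^{\theta})$.
- **(b)** There is a perfect marginal sampler with expected time $O(1)$. An exact sample from $\mu$ can be drawn in expected time $O(n)$.
- **(c)** A conditional marginal can be estimated to within $\pm\zeta$, with probability $2/3$, in time $O(\zeta^{-2\theta})$. Every algorithm for this task needs $\Omega(\zeta^{-2\theta_*})$ probes in the worst case.

For example, at constant $\varepsilon$, independent sets ($\lambda=1$) can be approximately counted in time $O(n^{1.44})$, $O(n^{1.75})$ and $O(n^{1.98})$ for $\Delta=3,4,5$ respectively. None of these cases is covered by [CCLZ]. In the range of [AFFGW] we have $\alpha<\Delta^{-k}$, so their exponent $1+1/(2k)$ improves to $1+1/(2k+1)$.

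**Theorem 2 (general spin systems).** Fix a permissive system and a constant $K$. There is $\theta<1$ such that, on all graphs of maximum degree at most $\Delta$ with total influence at most $K$:

- **(a)** $Z$ can be approximated in time $O(n\,(n/\varepsilon^2)^{\theta})$.
- **(b)** There is a perfect marginal sampler with expected time $O(1)$. An exact sample from $\mu$ can be drawn in expected time $O(n)$.
- **(c)** $Z$ can be approximated deterministically in time $(n/\varepsilon)^{O(1)}$.

Conversely, if a perfect marginal sampler for $G$ makes at most $L$ expected probes on every input, then the total influence is at most $2L+2$.

Part (c) was previously known under coupling independence [CFGZZ]. Known influence and coupling bounds give (a) and (b) in the following regimes, with all parameters fixed.

| Model | Subquadratic range in [CCLZ] | This paper | Hypothesis verified in |
|---|---|---|---|
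| Hard-core | $\lambda<\frac1{\Delta-1}$ | $\lambda<\lambda_c(\Delta)$ | Section 3 |
| Ising, edge weight $\beta$ | $\lvert\beta-1\rvert\le\frac1{2\Delta}$ | $\frac{\Delta-2}{\Delta}<\beta<\frac{\Delta}{\Delta-2}$ | [CLV23] |
| Colourings | $q>65\Delta$ | $q\ge\frac{11}6\Delta$; or $q\ge1.809\Delta$ and $\Delta\ge125$ | [CFGZZ] |
| Colourings, girth at least $g_0(\Delta)$ | $q>65\Delta$ | $q\ge\Delta+3$ | [CLMM] |

Theorem 2 also covers antiferromagnetic two-spin systems that are up-to-$\Delta$ unique with a fixed gap, since their total influence is bounded [CLV23]. The proofs of the two theorems use none of these cited results.

### 1.4 Method and credit

Our method shares features with the sum estimator of Beretta and Tětek [BT]. They sample terms in proportion to their weights and estimate the *reciprocal* of the sum without bias. They reuse each sample in many pair statistics, which is efficient because those statistics are uncorrelated. Their hybrid algorithm also separates heavy terms from light ones.

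Applied directly to the $q^n$ terms of $Z$, their estimator takes exponential time. We do not use their collision statistic itself. We estimate the short sums in a recursion for the marginals, with a similar reuse of samples:

- On a light branch, we sample one monomial in proportion to its weight.
- On a heavy branch, we estimate each variable once and reuse it in every monomial. The error then splits into uncorrelated terms.

The result is an unbiased estimator of $1/Z$.

Two further ingredients are needed. First, we expand the recursion around constant-accuracy approximations of the marginals. This makes the total weight of the monomials less than one throughout the uniqueness regime. Second, Lemma 6 shows that bounded total influence automatically decays with distance.

Other ideas I draw on are:

- Bernoulli factories [KO], and unbiased recursive estimators for the counting local lemma [LWYZZ, JMP];
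- batching of recursive calls [CCLZ];
- expansion around reference messages, used for matchings in [YZ];
- the potential method [LLY];
- revealing a boundary in random order [CLMM, CFGZZ], and tracking covariances under random pinning [CE].

## 2. Estimating a recursively defined sum

Let $(x_I)$ be a finite family of numbers, and fix constants $s,\nu\in(0,1)$ and $D$. An *$s$-representation* assigns to each index $I$:

- a centre $a_I$ and a scale $\rho_I>0$;
- children $I_1,\dots,I_k$ with $k\le D$, which may include $I$ itself;
- a multilinear polynomial $Q_I(z)=\sum_{S\subseteq[k]}c_S\prod_{j\in S}z_j$.

Write $y_I=(x_I-a_I)/\rho_I$, and call $w_j=\sum_{S\ni j}|c_S|$ the *weight* of child $j$. We require:

- **(R1)** $|y_I|\le1$ and $y_I=Q_I(y_{I_1},\dots,y_{I_k})$.
- **(R2)** $\sum_S|c_S|\le1$.
- **(R3)** $\sum_j w_j^s\le\nu$.
- **(R4)** The centre, scale, children and polynomial of $I$ can be computed in time $O(1)$.

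In our applications an index contains a pinning, and a child changes $O(1)$ of its entries. We make these changes in place and undo them on return, so passing to a child takes time $O(1)$. Children of weight zero are discarded.

By (R2), $Q_I$ maps $[-1,1]^k$ into $[-1,1]$. On this cube,

$$|\partial_jQ_I|\le w_j,\qquad\text{and}\qquad \sum_jw_j\le\sum_j w_j^s\le\nu.\tag{2}$$

**Proposition 3.** Given an $s$-representation, an index $I$ and $N\ge1$, one can compute in expected time $O(N^s)$ a random $\hat x$ with

$$\mathbb E\hat x=x_I,\qquad |\hat x-x_I|\le2\rho_I,\qquad \mathrm{Var}\,\hat x\le\rho_I^2N^{s-2}.$$

*Proof.* We use two procedures. All recursive calls use independent randomness.

> **Draw$(I)$.** Choose $S$ with probability $|c_S|$, and return $\mathrm{sign}(c_S)\prod_{j\in S}\mathrm{Draw}(I_j)$. With the remaining probability, return 0.
>
> **Est$(I,N)$.** If $N\le1$, return $\mathrm{Draw}(I)$. Otherwise compute $Y_j=\mathrm{Est}(I_j,w_jN)$ for each $j$, and return $Q_I(Y_1,\dots,Y_k)$.

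*Analysis of Draw.* A call makes $\sum_S|S||c_S|=\sum_jw_j\le\nu$ direct recursive calls in expectation. The expected total number of calls is therefore at most $1/(1-\nu)$. In particular Draw halts almost surely, with output in $\{-1,0,1\}$.

By independence, its means $m_I$ satisfy $m_I=Q_I(m_{I_1},\dots,m_{I_k})$. By (R1) and (2),

$$\max_I|m_I-y_I|\le\nu\max_I|m_I-y_I|.$$

Hence $m_I=y_I$.

*Mean and variance of Est.* The budget $N$ is multiplied by at most $\nu$ at each level, so we may induct on the depth of the recursion. We claim that the output lies in $[-1,1]$, has mean $y_I$, and has variance at most $N^{s-2}$. For $N\le1$ this follows from the analysis of Draw.

For $N>1$, the range follows from (R2). Write $y_j=y_{I_j}$. Multilinearity gives

$$Q_I(Y)-y_I=\sum_j(Y_j-y_j)\,\partial_jQ_I(Y_1,\dots,Y_{j-1},y_j,\dots,y_k).$$

The $j$th term has mean zero given $Y_1,\dots,Y_{j-1}$, and these variables determine the earlier terms. So the terms are centred and uncorrelated. By (2) and (R3),

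$$\mathrm{Var}\,Q_I(Y)\le\sum_jw_j^2(w_jN)^{s-2}=N^{s-2}\sum_jw_j^s\le N^{s-2}.$$

*Running time.* By (R3), the $s$th powers of the budgets at depth $\ell$ sum to at most $\nu^\ell N^s$. So at most $N^s/(1-\nu)$ calls have budget greater than 1. Each has at most $D$ children, and each call with budget at most 1 takes expected time $O(1)$.

Return $\hat x=a_I+\rho_I\,\mathrm{Est}(I,N)$. ∎

**Proposition 4.** Suppose every marginal $\mu_v^\tau(e)$ with $e$ allowed has an estimator as in Proposition 3, with scale at most $b/(2q)$. Then statements (a) and (b) of the theorems hold with $\theta=s/(2-s)$.

*Proof.* (a) Order the vertices $v_1,\dots,v_n$ and greedily find $\omega$ of positive weight. Let $x_i\ge b$ be the probability of $\omega_{v_i}$ given $\omega_{v_1},\dots,\omega_{v_{i-1}}$. Then $\prod_ix_i=\mathrm{wt}(\omega)/Z$.

Estimate the $x_i$ independently with $N=(100n/\varepsilon^2)^{1/(2-s)}$. Each estimate is positive and has relative variance at most $\varepsilon^2/(100n)$. Their product $\Pi$ is unbiased, with relative variance at most

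$$\Big(1+\frac{\varepsilon^2}{100n}\Big)^n-1\le\frac{\varepsilon^2}{50}.$$

By Chebyshev's inequality, $\Pi\in(1\pm\varepsilon/2)\,\mathrm{wt}(\omega)/Z$ with probability at least $0.92$. In that case $\mathrm{wt}(\omega)/\Pi\in(1\pm\varepsilon)Z$.

The expected time is $O(nN^s)$. Aborting at ten times this bound gives a worst-case bound and adds at most $0.1$ to the failure probability.

(b) Using $N=1$, estimate the probabilities of all allowed spins at $v$ except one. Give the last spin one minus their sum. Every entry is within $(q-1)b/q<b$ of its true value. We therefore have a random probability vector whose mean is $\mu_v^\tau$, and a spin drawn from it has law exactly $\mu_v^\tau$.

Sampling and pinning the vertices one at a time gives an exact sample from $\mu$. ∎

## 3. The hard-core model: proof of Theorem 1

### 3.1 Contraction at rate $\alpha$

An index is a pair $I=(U,v)$ with $v\in U\subseteq V$. Let $x_I=Z(G[U-v])/Z(G[U])$, the probability that $v$ is unoccupied in $G[U]$.

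A pinning amounts to deleting the pinned vertices and the neighbours of the occupied ones. So every marginal of an allowed spin is $1$, $x_I$ or $1-x_I$, and it suffices to represent the family $(x_I)$.

Let $v_1,\dots,v_k$ be the neighbours of $v$ in $U$, in a fixed order. Put $I_j=(U\setminus\{v,v_1,\dots,v_{j-1}\},v_j)$. Splitting on whether $v$ is occupied and telescoping gives the standard recursion

$$x_I=F(x_{I_1},\dots,x_{I_k}),\qquad F(z)=\frac1{1+\lambda z_1\cdots z_k}.$$

Here $k\le\Delta$. The vertex of each $I_j$ has at most $d$ remaining neighbours, because $v$ has been deleted.

Let $x_-=1/(1+\lambda)$, $x_+=1/(1+\lambda x_-^\Delta)$ and $\mathcal X=[x_-,x_+]\subset(0,1)$. Then $F$ maps $[x_-,1]^k$ into $\mathcal X$, and every $x_I$ lies in $\mathcal X$.

Set $\gamma=\alpha/(1+\alpha)$ and $\phi(z)=z(1-z)^\gamma$. Since $\partial_jF=-F(1-F)/z_j$, we have

$$L_j(z):=\frac{|\partial_jF(z)|\,\phi(z_j)}{\phi(F(z))}=(1-F(z))^{1-\gamma}(1-z_j)^\gamma\le1 .$$

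**Lemma 5.** If $k\le d$ and $z\in(0,1]^k$, then $\sum_jL_j(z)\le\alpha$.

*Proof.* Pad $z$ with ones so that $k=d$. The function $t\mapsto(1-\exp(-t))^\gamma$ is concave on $[0,\infty)$, and $F$ depends only on $\prod_j z_j$. By Jensen's inequality we may assume that all $z_j$ equal $1-p$ for some $p\in[0,1)$. The case $p=0$ is trivial.

The sum is now $d\,(1-F)^{1-\gamma}p^\gamma$, where $F=1/(1+\lambda(1-p)^d)$. Since $\gamma/(1-\gamma)=\alpha$, its logarithmic derivative in $p$ is

$$\frac{1-\gamma}{p}\Big(\alpha-\frac{dp\,F}{1-p}\Big).$$

The bracket decreases in $p$. It vanishes at $p=p_*$, where $F=1-p_*$. So the maximum of the sum is $dp_*=\alpha$. ∎

Let $\Phi'=1/\phi$ on $\mathcal X$. In the coordinate $\Phi$, the partial derivatives of $F$ have absolute values $L_j$. Thus $F$ is $\alpha$-Lipschitz in the maximum norm when $k\le d$, and $\Delta$-Lipschitz when $k=\Delta$. The latter case occurs only at the root of the recursion.

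Since $\Phi$ is bi-Lipschitz on $\mathcal X$, truncating the recursion at depth $\ell$ with value $x_-$ gives error $O(\alpha^\ell)$. Consequently, for any constant $\rho>0$, we can compute deterministically in time $O(1)$ a centre

$$a_I\in\mathcal X\quad\text{with}\quad|a_I-x_I|\le\rho^2 .$$

### 3.2 The representation

Put $s=2\theta/(1+\theta)$, so that $s/(2-s)=\theta$. The condition $\theta>\theta_*$ is equivalent to $d^{1-s}\alpha^s<1$. Fix $\nu$ with

$$\max\{d^{1-s}\alpha^s,\,1/2\}<\nu<1.$$

We choose $\rho$ last. The implicit constants in the coefficient estimates below do not depend on it.

The map $F$ is not a polynomial. We remove the division by making $I_0=I$ an additional child. With $a=(a_{I_1},\dots,a_{I_k})$, define

$$P_I(z_0,z_1,\dots,z_k)=z_0+F(a)\,(1-z_0-\lambda z_0z_1\cdots z_k).$$

This polynomial is multilinear with bounded coefficients, and $P_I(x_{I_0},\dots,x_{I_k})=x_I$. At the point $(a_I,a)$,

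$$\partial_0P_I=0,\qquad \partial_jP_I=\frac{a_I}{F(a)}\,\partial_jF(a)\quad(j\ge1).$$

Also $a_I=F(a)+O(\rho^2)$.

Let $g_I=1$ if $k\le d$, and $g_I=(2\Delta)^{1/s}$ if $k=\Delta$. Then $g_{I_j}=1$ for all $j\ge1$. Define

$$\rho_I=\rho\,g_I\,\phi(a_I),\qquad Q_I(z)=\frac{P_I\big((a_{I_j}+\rho_{I_j}z_j)_{j=0}^k\big)-a_I}{\rho_I}.$$

All scales are $\Theta(\rho)$, so $|y_I|=O(\rho)$. The identity in (R1) holds by construction. Expanding $Q_I$ shows that:

- the constant coefficient is $O(\rho^2)/\rho_I=O(\rho)$;
- every coefficient of degree at least two is $O(\rho)$;
- the linear coefficient of $z_0$ is zero;
- for $j\ge1$, the linear coefficient of $z_j$ has absolute value $(1+O(\rho^2))L_j(a)/g_I$.

Hence $w_0=O(\rho)$ and $w_j\le L_j(a)/g_I+O(\rho)$ for $j\ge1$.

If $k\le d$, Lemma 5 and Hölder's inequality give $\sum_jL_j(a)^s\le d^{1-s}\alpha^s$. If $k=\Delta$, then $\sum_j(L_j(a)/g_I)^s\le1/2$. In both cases,

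$$\sum_jw_j^s\le\max\{d^{1-s}\alpha^s,1/2\}+O(\rho^s).$$

For a small enough constant $\rho$, this is at most $\nu$. It follows that $\sum_S|c_S|\le|c_\emptyset|+\sum_jw_j\le O(\rho)+\nu$. Decreasing $\rho$ if necessary, this is at most 1, and also $|y_I|\le1$ and $\rho_I\le b/4$.

Thus (R1)–(R4) hold, and Proposition 4 proves parts (a) and (b). The upper bound in (c) follows from Proposition 3 with $N=(12/\zeta^2)^{1/(2-s)}$, Chebyshev's inequality and the same abort rule.

### 3.3 The lower bound in (c)

Take the complete $d$-ary tree of height $\ell$. Each leaf is either free, with value $x_-$, or pinned unoccupied, with value $1$. Applying $F$ up the tree gives the probability that the root is unoccupied.

Let the leaf values vary over $[x_-,1]$. Every value at height $i\ge1$ lies in $\mathcal X$. By contraction, it is within $O(\alpha^i)$ of the fixed point $1-p_*$.

We have $\partial\ln F/\partial\ln z_j=-(1-F)$. So the derivative of the log root value with respect to a log leaf value is

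$$(-1)^\ell\prod_{i=1}^\ell(1-z^{(i)}),$$

where $z^{(i)}$ is the value of the leaf's ancestor at height $i$. Each factor is at least $\max\{1-x_+,\ p_*-O(\alpha^i)\}$. Since $\sum_i\alpha^i<\infty$, the product is $\Omega(p_*^\ell)$.

Therefore pinning one more leaf always moves the root value in the same direction, by at least $\delta_\ell=c\,p_*^\ell$ for a constant $c>0$. The sets of pinned leaves whose root values lie in a given half-open interval of length $\delta_\ell$ thus form an antichain.

Pin each leaf independently with probability $1/2$. Consider an algorithm making at most $d^\ell/2$ probes, and condition on its randomness and the answers it receives. The $m\ge d^\ell/2$ unprobed leaves are still uniform. By Sperner's theorem, any antichain has conditional probability at most $\binom m{\lfloor m/2\rfloor}2^{-m}\le m^{-1/2}$. The algorithm therefore succeeds with probability at most

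$$(2\zeta/\delta_\ell+1)\,(d^\ell/2)^{-1/2}.$$

Choose the largest $\ell$ with $\delta_\ell\sqrt{d^\ell/2}\ge8\zeta$. For small $\zeta$ the success probability is below $2/3$. Since $dp_*^2=d^{-1/\theta_*}$, we have $d^\ell=\Theta(\zeta^{-2\theta_*})$. This completes the proof of Theorem 1. ∎

## 4. General spin systems: proof of Theorem 2

Assume that the total influence is at most $K$. Define

$$M(r)=\max_{\tau,v}\sum_{u:\ \mathrm{dist}(u,v)\ge r}\Psi^\tau(v,u)\ \le K .$$

### 4.1 Pinning a thick ring

Fix a pinning $\tau$, a free vertex $v$ and an integer $r\ge1$. The *ring* is the set $\{u:r\le\mathrm{dist}(u,v)<2r\}$. We consider pinnings $\sigma$ that extend $\tau$ only inside the ring. Let $R(\sigma)$ be the set of free ring vertices.

Call $\sigma$ *open* if a path of free vertices joins $v$ to a vertex at distance $2r$, and *closed* otherwise. If $\sigma$ is open, then $R(\sigma)\ne\emptyset$. If $\sigma$ is closed, the free component of $v$ lies within distance $2r-1$ of $v$. In that case $\mu_v^\sigma$ can be computed by enumeration on this component, and $X_v$ is independent of all spins at distance at least $2r$.

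Give each free ring vertex an independent exponential clock of rate 1, and pin it to an allowed spin when its clock rings. Let $T$ be the first time the pinning is closed. This time does not depend on the spins chosen.

A path witnessing openness contains $r$ consecutive ring vertices, the first at distance exactly $r$. To find them, start from the last visit to distance $r$ before the path first reaches distance $2r$. There are at most $\Delta^{2r}$ such segments, so

$$\Pr(T>t)\le(\Delta^2\exp(-t))^r.\tag{3}$$

Let $H(\sigma)$ be the expectation of $T$ when the process starts from $\sigma$. Integrating (3) gives

$$H(\sigma)\le2\ln\Delta+1.\tag{4}$$

This bound does not depend on $r$. We have $H(\sigma)=0$ for closed $\sigma$. For open $\sigma$, with $m=|R(\sigma)|$, conditioning on the first clock gives

$$H(\sigma)=\frac1m+\frac1m\sum_{u\in R(\sigma)}H(\sigma+(u,\cdot)),\tag{5}$$

where the spin assigned to $u$ is irrelevant.

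### 4.2 Bounded influence decays

**Lemma 6.** For every $r\ge1$,

$$M(2r)\le\Big(1-\tfrac12(2\Delta^2)^{-K/b}\Big)M(r).$$

*Proof.* Run the clock process from $\tau$. When the clock of $u$ rings, draw its spin from its current conditional marginal. This defines a finite continuous-time Markov chain $(\sigma_t)$. Put

$$\Gamma(\sigma)=\sum_{u':\ \mathrm{dist}(u',v)\ge2r}\Psi^\sigma(v,u').$$

For $u\in R(\sigma)$ and any random variables $Y,Y'$, the law of total covariance says

$$\mathrm{Cov}^\sigma(Y,Y')=\sum_f\mu_u^\sigma(f)\,\mathrm{Cov}^{\sigma+(u,f)}(Y,Y')+\sum_f\frac{\mathrm{Cov}^\sigma(Y,\mathbf 1_{X_u=f})\,\mathrm{Cov}^\sigma(\mathbf 1_{X_u=f},Y')}{\mu_u^\sigma(f)},$$

where $f$ ranges over the allowed spins.

Let $Y$ and $Y'$ be spin indicators at $v$ and $u'$. Take absolute values, and sum over both spins and over all $u'$ at distance at least $2r$ from $v$. Using $\mu_u^\sigma(f)\ge b$ and $\sum_{u'}\Psi^\sigma(u,u')\le K$, we get

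$$\Gamma(\sigma)-\sum_f\mu_u^\sigma(f)\,\Gamma(\sigma+(u,f))\le\frac Kb\,\Psi^\sigma(v,u).\tag{6}$$

By the definition of $M(r)$,

$$\sum_{u\in R(\sigma)}\Psi^\sigma(v,u)\le M(r)-\Gamma(\sigma).\tag{7}$$

Let $\psi(t)=M(r)-\mathbb E\,\Gamma(\sigma_t)$. Its derivative is the expectation of the left side of (6) at $\sigma=\sigma_t$, summed over $u\in R(\sigma_t)$. So (6) and (7) give $\psi'\le(K/b)\psi$. At time $t_0=\ln(2\Delta^2)$, Grönwall's inequality yields

$$\psi(t_0)\le(2\Delta^2)^{K/b}\,\psi(0).$$

On the other hand, $\Gamma\le M(r)$ always, and $\Gamma=0$ on closed pinnings. By (3), $\sigma_{t_0}$ is closed with probability at least $1/2$. Hence $\psi(t_0)\ge M(r)/2$, and

$$M(r)-\Gamma(\tau)=\psi(0)\ge\tfrac12(2\Delta^2)^{-K/b}M(r).$$

This holds for all $\tau$ and $v$, which proves the lemma. ∎

In particular $M(r)\to0$, at a rate that depends only on $K$, $b$ and $\Delta$.

### 4.3 A local recursion with small gradient

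An index is now a triple $I=(\tau,v,e)$ with $v$ free and $e$ allowed. Its value is $x_I=\mu_v^\tau(e)$. We use one variable $z_J$ for each index $J$, and write $x$ for the vector of true values.

**Lemma 7.** For every constant $\xi>0$, one can compute from $I$ in time $O(1)$ a multilinear polynomial $P_I$, with boundedly many variables and bounded coefficients, such that

$$P_I(x)=x_I,\qquad \|\nabla P_I(x)\|_1\le\xi,\qquad P_I(0)\in[0,1],\qquad |P_I(0)-x_I|\le\xi .$$

*Proof.* By Lemma 6, choose a constant $r$ with $(q/b)(2\ln\Delta+1)M(r)\le\xi$. We define a polynomial $P_\sigma$ for each extension $\sigma$ of $\tau$ inside the ring. The definition, and every induction below, is on $m=|R(\sigma)|$.

If $\sigma$ is closed, let $P_\sigma$ be the constant $\mu_v^\sigma(e)$. If $\sigma$ is open, let $f_u$ be the smallest spin allowed at $u$ under $\sigma$, and put

$$P_\sigma=\frac1m\sum_{u\in R(\sigma)}\Big[P_{\sigma+(u,f_u)}+\sum_{f\ne f_u}z_{(\sigma,u,f)}\big(P_{\sigma+(u,f)}-P_{\sigma+(u,f_u)}\big)\Big].$$

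Again $f$ ranges over allowed spins. Set $P_I=P_\tau$.

The variables of $P_{\sigma+(u,f)}$ have pinnings that strictly extend $\sigma$, so $P_\sigma$ is multilinear. The construction reads only the ball of radius $2r$ around $v$. Its running time, number of variables and coefficients are therefore bounded by constants.

By induction and the law of total probability, $P_\sigma(x)=\mu_v^\sigma(e)$. Also $P_\sigma(0)$ is an average of probabilities, so it lies in $[0,1]$.

For the two inequalities, note that

$$\mu_v^{\sigma+(u,f)}(e)-\mu_v^\sigma(e)=\frac{\mathrm{Cov}^\sigma(\mathbf 1_{X_v=e},\mathbf 1_{X_u=f})}{\mu_u^\sigma(f)}.$$

Consequently,

$$\sum_{u\in R(\sigma)}\sum_f\big|\mu_v^{\sigma+(u,f)}(e)-\mu_v^\sigma(e)\big|\le\frac{M(r)}b.\tag{8}$$

For open $\sigma$, differentiate the definition of $P_\sigma$ at $x$. By (8) and the triangle inequality,

$$\|\nabla P_\sigma(x)\|_1\le\frac{qM(r)}{bm}+\frac1m\sum_{u}\sum_f\mu_u^\sigma(f)\,\|\nabla P_{\sigma+(u,f)}(x)\|_1 .$$

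Evaluating the definition at $0$ instead gives

$$|P_\sigma(0)-\mu_v^\sigma(e)|\le\frac{M(r)}{bm}+\frac1m\sum_u\big|P_{\sigma+(u,f_u)}(0)-\mu_v^{\sigma+(u,f_u)}(e)\big| .$$

Both left sides vanish for closed $\sigma$. Comparing with (5), induction bounds both by $(q/b)M(r)H(\sigma)$. By (4) this is at most $\xi$. ∎

### 4.4 The representation and the algorithms

Let $P_I$ be the polynomials of Lemma 7 for $\xi=1/8$. Let $D\ge2$ bound their numbers of variables. Write $\partial_S$ for the mixed partial derivative in the variables of $S$. Choose a constant $B\ge1$ such that

$$\sum_S|S|\,|\partial_SP_I(z)|\le B$$

for all $I$ and all $z$ in the unit cube. Put

$$\rho=\min\Big\{\frac1{8B},\frac b{2q}\Big\},\qquad \eta=\frac\rho{4B}.$$

Apply Lemma 7 a second time, with $\xi=\eta$, and let $a_I\in[0,1]$ be the constant term of the resulting polynomial. Then $|a_I-x_I|\le\eta$. This second application supplies only the centres, so it does not affect $P_I$, $D$ or $B$.

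The children of $I$ are the indices of the variables of $P_I$. Let $a$ be the vector of their centres, and define

$$\rho_I=\rho,\qquad Q_I(z)=\frac{P_I(a+\rho z)-a_I}{\rho}.$$

Conditions (R1) and (R4) are immediate. For nonempty $S$ we have $c_S=\rho^{|S|-1}\partial_SP_I(a)$. The mean value theorem and the choice of $B$ give

$$|c_\emptyset|\le\frac{(B+1)\eta}\rho\le\frac12,\qquad \sum_{|S|=1}|c_S|\le\frac18+B\eta\le\frac14,\qquad\sum_{|S|\ge2}|S||c_S|\le B\rho\le\frac18 .$$

So (R2) holds and $\sum_jw_j\le1/2$. By Hölder's inequality,

$$\sum_jw_j^s\le D^{1-s}2^{-s}=:\nu.$$

For $s<1$ sufficiently close to 1 we have $\nu<1$, which is (R3). Proposition 4 now proves parts (a) and (b).

For part (c), evaluate the recursion (R1) to depth $\ell$, using the value 0 at the leaves. All values stay in $[-1,1]$. By (2), the error in $y_I$ is at most $\nu^\ell$, and the time is $O(D^\ell)$. Taking $\ell=O(\log(2n/\varepsilon))$ gives each factor $x_i$ in the proof of Proposition 4 to relative error $\varepsilon/(4n)$. This determines $Z$ to within a factor $1\pm\varepsilon$ in polynomial time.

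### 4.5 The converse

Fix $\tau$ and a free vertex $v$. Let $\pi_u$ be the probability that the sampler probes $u$ on input $(\tau,v)$, so that $\sum_u\pi_u\le L$.

Take a free vertex $u\ne v$ and an allowed spin $f$. Run the sampler on $\tau$ and on $\tau+(u,f)$ with the same randomness. The two runs agree unless the first probes $u$. Hence

$$d_{TV}\big(\mu_v^{\tau+(u,f)},\mu_v^\tau\big)\le\pi_u .$$

By (1) and symmetry, $\Psi^\tau(v,u)\le2\pi_u$. Since $\Psi^\tau(v,v)\le2$, the total influence is at most $2L+2$. This completes the proof of Theorem 2. ∎

## 5. Scope

The results require fixed maximum degree and do not cover $\lambda=\lambda_c$ itself. The saving $1-\theta_*$ tends to zero as $\lambda$ approaches $\lambda_c$. The constants in Theorem 2 are very large, and I have not optimised them. Theorem 1(c) shows that $\theta_*$ is optimal for estimating a single marginal. It is not a lower bound for approximating $Z$, where work might be shared between vertices.
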